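# Test elements exist in all excellent rings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every reduced excellent ring of prime characteristic has a completely stable big test element, and that its big test ideal commutes with localization and completion. Neither $F$-finiteness nor finite Krull dimension is assumed. We also prove that the Frobenius of every excellent regular ring is intersection flat. In finite Krull dimension we prove a version in all characteristics, which gives a uniform direct summand theorem for singular rings. The starting point is Matsui and Takahashi's use of a single cohomology annihilator to control all Frobenius pushforwards at once.

## 1. Introduction

Let $R$ be a noetherian ring of prime characteristic $p$, and let $R^\circ$ be the complement of its minimal primes. For an element $u$ of a module $M$ and $q=p^e$, let $u^q$ be the image of $u$ in $F^{e*}M$. Thus $xu^q=0$ means that $F^e_*x\otimes u=0$ in $F^e_*R\otimes_RM$. The tight closure of zero and the *big test ideal* are
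$$0^*_M=\{u\in M: \text{for some }x\in R^\circ,\ xu^q=0\text{ for all }q\gg0\},\qquad \tau_b(R)=\bigcap_M\operatorname{Ann}_R0^*_M,$$
where $M$ runs over all $R$-modules.

An element of $\tau_b(R)\cap R^\circ$ is a *big test element*. It is in particular a test element in the sense of [HH90]. It is *completely stable* if it remains a big test element in every $\widehat{R_{\mathfrak q}}$. The ring is *strongly $F$-regular* if $\tau_b(R)=R$.

Whether every reduced excellent ring has a test element is a basic question of tight closure theory, going back to its foundation by Hochster and Huneke.

### Previous results

Test elements were known to exist in a reduced excellent ring $R$ in the following cases:

* $R$ is $F$-finite, or essentially of finite type over an excellent local ring (Hochster–Huneke [HH89, HH94]);
* $\dim R\le2$ (Aberbach [Ab]);
* $R$ is $F$-pure, or a quotient of an excellent regular ring whose Frobenius is intersection flat (Sharp [Sh1, Sh2]);
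* $R$ is of finite type over an affinoid algebra, or an adic completion of a reduced affinoid algebra (Datta–Epstein–Schwede–Tucker [DEST]).

The paper [DEST] also announces the case of quotients of excellent regular rings with Ohm–Rush Frobenius. Compatibility of $\tau_b$ with localization and completion is classical for $F$-finite rings; see [LS]. For general excellent rings, the $F$-pure and strongly $F$-regular loci are open, by work of Hochster–Yao [HY] and Lyu–Meng [LM].

### New results

**Theorem A.** *Let $R$ be a quasi-excellent ring of characteristic $p$ that is reduced at its minimal primes.*

1. *If $R_c$ is regular, or more generally strongly $F$-regular, then a power of $c$ lies in $\tau_b(R)$.*
2. *If $R\to S$ is a regular homomorphism of quasi-excellent rings, then $\tau_b(S)=\tau_b(R)S$. In particular, $\tau_b$ commutes with localization and with completion at a prime.*
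3. *$R$ has a big test element, and every big test element is completely stable.*

The hypothesis on minimal primes is necessary for a test element to exist [Sh2].

**Theorem B.** *The Frobenius of an excellent regular ring $R$ of characteristic $p$ is intersection flat. That is, for every family of submodules $M_\lambda$ of a finitely generated module,*
$$\bigcap_\lambda\,(M_\lambda\otimes F_*R)=\Big(\bigcap_\lambda M_\lambda\Big)\otimes F_*R .$$

In [DEST] this is proved for Tate algebras, for rings essentially of finite type over an excellent local ring, and for families of radical ideals. Theorem B and its consequence for quotients of regular rings were announced in the 2021 preprint [Ep]. The later paper [DEST], coauthored by the author of [Ep], treats both as unresolved, and we do not use [Ep].

The next two results hold in every characteristic. A *branch* of $R$ is a complete local domain $T=\widehat{R_{\mathfrak q}}/P$, where $\mathfrak q\in\operatorname{Spec}R$ and $P$ is a minimal prime of $\widehat{R_{\mathfrak q}}$. The trace ideal of a $T$-module $B$ is $\operatorname{tr}_T(B)=\sum_{\phi:B\to T}\phi(B)$.

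**Theorem C.** *Let $R$ be quasi-excellent of finite Krull dimension, and suppose $R_c$ is regular. There is an integer $N$ such that, for every branch $T$ of $R$:*

1. *$c^N\in\operatorname{tr}_T(B)$ for every big Cohen–Macaulay $T$-module $B$;*
2. *$c^N\in\tau_b(T)$ if $T$ has prime characteristic.*

**Corollary D.** *Suppose in addition that $R$ is reduced. There is an integer $N'$ with the following properties.*

1. *For every module-finite extension $R\subseteq A$, some $R$-linear map $A\to R$ sends $1$ to $c^{N'}$.*
2. *If $R$ has prime characteristic, then $c^{N'}$ lies in $\tau_b(R)$ and in every $\tau_b(\widehat{R_{\mathfrak q}})$.*

In mixed characteristic, results of this kind were known for perfectoid big Cohen–Macaulay algebras over one complete local domain [MS, MSTWW], and for schemes of finite type over suitable discrete valuation rings [BMP+]. Theorem C is uniform over all points and all big Cohen–Macaulay modules.

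### Method and credit

To compute the categorical entropy of $F_*$, Matsui and Takahashi [MT, §4] choose one element that kills all high Ext modules. Because it does not depend on the module, it controls high syzygies of every $F^e_*R$ simultaneously.

Such an element also kills the high Tor modules of *arbitrary* modules, so it can replace finite generation of $F_*R$. In §3 we use local cohomology to bring this control down to $\operatorname{Tor}_1$, and deduce Theorem C. This already solves the test element problem in finite Krull dimension.

A domain of infinite dimension has no nonzero cohomology annihilator. In §4 we therefore give a second argument, independent of §3, which also yields the base change statements. It combines the dévissage of Frobenius pushforwards along prime filtrations, as in [MT], with generic local duality in the spirit of [HY] and [LM, Appendix A]. The final step, in §5, follows Hochster and Huneke's proof for $F$-finite rings.

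## 2. Conventions and dualizing complexes

Rings are commutative and, except for big Cohen–Macaulay algebras and auxiliary tensor products, noetherian. We use the standard properties of a quasi-excellent ring $R$:

* its essentially finite type algebras are quasi-excellent and have open regular loci;
* its normalization is finite if $R$ is reduced;
* the maps $R\to\widehat{R_{\mathfrak q}}$ are regular.

We write $E_{\mathfrak q}$ for the injective hull of $R/\mathfrak q$. The categories $D^b_f(R)\subseteq D^-_f(R)$ consist of the bounded, respectively bounded above, complexes with finitely generated cohomology.

A statement holds *for general $\mathfrak q\supseteq\mathfrak p$* if it holds on a nonempty open subset of $V(\mathfrak p)$. Noetherian induction gives the following principle.

**(N)** If a nonempty open subset of $V(\mathfrak p)$ is chosen for every prime $\mathfrak p$, then finitely many of these subsets cover $\operatorname{Spec}R$.

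Call $\omega\in D^b_f(R)$ *pointwise dualizing* if every $\omega_{\mathfrak q}$ is dualizing. If $\dim R<\infty$, such a complex is dualizing [Ha, V.8]. The next lemma is a slight refinement of Lyu's [Ly, Theorem 6.5], and we include a proof.

**Lemma 2.1.** *Let $R$ be quasi-excellent. There is an étale $R$-algebra $R'$ with a pointwise dualizing complex, such that every prime of $R$ lies under a prime of $R'$ with the same residue field.*

*Proof.* Over a local ring with residue field $k$, a complex $\omega\in D^b_f$ is dualizing if and only if $\operatorname{RHom}(k,\omega)$ is a shift of $k$ [Ha, V.3.4].

We first show that if $A$ is quasi-excellent and $\omega\in D^b_f(A)$, then the locus where $\omega$ is dualizing is open. This locus is stable under generization. So it suffices to show that if it contains $\mathfrak p$, then it contains the general $\mathfrak q\supseteq\mathfrak p$.

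Put $D=A/\mathfrak p$, and shift $\omega$ so that $\operatorname{RHom}(D,\omega)_{\mathfrak p}$ lies in degree $0$. Let $K$ be the Koszul chain complex on $m$ generators of $\mathfrak p$. Choose $b>m$ with $\operatorname{Ext}^i(K,\omega)=0$ for $i>b$. After inverting an element outside $\mathfrak p$, we may assume:

* $D$ is regular and all $H_j(K)$ are free over $D$;
* $\operatorname{Ext}^0(D,\omega)\cong D$, and $\operatorname{Ext}^i(D,\omega)=0$ for $0\ne i\le b$.

For $i>b$, the triangle $\tau_{\ge1}K\to K\to D$ shows that $\operatorname{Ext}^i(D,\omega)$ is filtered by subquotients of the modules $\operatorname{Ext}^{i-1-j}(H_j(K),\omega)$ with $1\le j\le m$. These vanish by induction on $i$. Thus $\operatorname{RHom}_A(D,\omega)\cong D$. For $\mathfrak q\supseteq\mathfrak p$ it follows that
$$\operatorname{RHom}_{A_{\mathfrak q}}(k(\mathfrak q),\omega_{\mathfrak q})\cong\operatorname{RHom}_{D_{\mathfrak q}}(k(\mathfrak q),D_{\mathfrak q}),$$
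which is a shift of $k(\mathfrak q)$. This proves openness.

Now fix $\mathfrak p\in\operatorname{Spec}R$. The henselization $R^h_{\mathfrak p}$ is excellent, and an excellent henselian local ring has a dualizing complex [Hi]. This complex descends to an étale neighbourhood $(A,\mathfrak p')$ with $k(\mathfrak p')=k(\mathfrak p)$. It is dualizing at $\mathfrak p'$ by the residue field criterion, and hence everywhere after shrinking $A$.

The map $R/\mathfrak p\to A/\mathfrak p'$ is birational and of finite type. So the general $\mathfrak q\supseteq\mathfrak p$ lifts to $A$ with the same residue field. By (N), a finite product of such rings $A$ serves as $R'$. ∎

## 3. Test elements from cohomology annihilators

We use two known theorems about a quasi-excellent ring $R$ of finite Krull dimension.

**(CA)** *If $R_c$ is regular, there is an $n$ such that a fixed power of $c$ kills $\operatorname{Ext}^i_R(M,M')$ for all $i>n$ and all finitely generated $M,M'$.*

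Indeed, $\operatorname{mod}R$ has a strong generator by Aoki [Ao] and Dey–Lank–Takahashi [DLT]. The cohomology annihilator ideal then defines the singular locus, by Iyengar–Takahashi [IT, Theorem 1.1].

**(BS)** *If $R$ is reduced, there is an $\ell$ such that $\overline{J^\ell}\subseteq J$ for every ideal $J$.*

This is the uniform Briançon–Skoda theorem of Ma–McDonald–R.G.–Schwede [MMRS]. The same $\ell$ works for all localizations of $R$.

In (CA), multiplication by the given power of $c$ on an $n$th syzygy of $M$ factors through a free module. So that power kills $\operatorname{Tor}^R_i(M,-)$ for $i>n$. By direct limits, this holds for *all* modules $M$.

We also need a remark on branches. Let $R$ be reduced and quasi-excellent, let $c$ lie in the conductor of its normalization $\overline R$, and put $S=\widehat{R_{\mathfrak q}}$. Since $R\to S$ is regular, $S$ is reduced and $\overline R\otimes_RS$ is its normalization. The latter contains the idempotent $\epsilon_P$ attached to each minimal prime $P$ of $S$. Hence $c_P=c\epsilon_P$ lies in $S$, and
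$$\sum_Pc_P=c,\qquad c_PP=0,\qquad c-c_P\in P,\qquad c_P\in P'\ \text{ for minimal }P'\ne P.\tag{3.1}$$

### Set-up for Theorem C

Let $R'$ be as in Lemma 2.1. Every branch of $R$ is a branch of $R'$, and hence of $R'/\mathfrak p_0$ for one of the finitely many minimal primes $\mathfrak p_0$ of $R'$. The ring $(R'/\mathfrak p_0)_c$ is regular, and there is nothing to prove if $c\in\mathfrak p_0$.

We may therefore assume that $R$ is a domain with a dualizing complex $\omega$, and that $c\ne0$. Shift $\omega$ so that it lies generically in degree $0$. After replacing $c$ by a power, there are $n$ and $r$ such that:

* **(a)** $c\operatorname{Tor}^R_i(-,-)=0$ for $i>n$;
* **(b)** in $D(R)$, multiplication by $c$ on $\omega$ factors through $R^r$, and multiplication by $c$ on $R$ factors through $\omega^r$;
* **(c)** $c$ lies in the conductor.

For (b), note that $\omega_c$ is an invertible $R_c$-module. So $\omega_c$ is a summand of $R_c^r$ and $R_c$ is a summand of $\omega_c^r$ for some $r$. Morphisms in $D^b_f(R)$ commute with localization, so we can clear denominators.

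Fix a prime $\mathfrak q$ of height $d$, and a branch $T=S/P$ with $S=\widehat{R_{\mathfrak q}}$. A ring with a dualizing complex is universally catenary, so $\dim T=d$. Write $\mathrm R\Gamma$ for local cohomology at the maximal ideal of $R_{\mathfrak q}$. Then $\mathrm R\Gamma\,\omega_{\mathfrak q}\cong E_{\mathfrak q}[-d]$. Put $a=c^{n+3}$.

**Proposition 3.1.** *Let $B$ be a big Cohen–Macaulay $T$-module or, in characteristic $p$, any of the modules $F^e_*T$. Then $a\operatorname{Tor}_i^{R_{\mathfrak q}}(M,B)=0$ for all $i\ge1$ and all $\mathfrak q$-power torsion $R_{\mathfrak q}$-modules $M$.*

*Proof.* Localize the first factorization in (b) and apply $\mathrm R\Gamma$. We find that multiplication by $c$ on $E_{\mathfrak q}$ factors through $(\mathrm R\Gamma R_{\mathfrak q})^r[d]$. The Čech complex on a system of parameters represents this object by flat modules in homological degrees $0,\dots,d$. Hence $c\operatorname{Tor}_i(E_{\mathfrak q},-)=0$ for $i>d$.

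Embed $M$ in a direct sum $I$ of copies of $E_{\mathfrak q}$. The quotient $I/M$ is again torsion, and
$$\operatorname{Tor}_{i+1}(I/M,-)\to\operatorname{Tor}_i(M,-)\to\operatorname{Tor}_i(I,-)$$
is exact. Descending induction on $i$, starting from (a), gives
$$c^{n+1}\operatorname{Tor}_i(M,-)=0\qquad\text{for }i>d.\tag{3.2}$$

Next we claim that multiplication by $c^2$ on $\mathrm R\Gamma B$ factors through $H[-d]$ for some module $H$. If $B$ is big Cohen–Macaulay, then $\mathrm R\Gamma B$ itself has this form.

For the other case, (3.1) shows that multiplication by $c$ on $T$ factors as $T\xrightarrow{c_P}S\to T$. By (b), multiplication by $c$ on $\mathrm R\Gamma S=\mathrm R\Gamma R_{\mathfrak q}$ factors through $E_{\mathfrak q}^r[-d]$. So multiplication by $c^2$ on $\mathrm R\Gamma T$ factors through $E^r_{\mathfrak q}[-d]$, and hence so does multiplication by $c^{2q}$. The exact functor $F^e_*$ commutes with $\mathrm R\Gamma$ and turns multiplication by $c^{2q}$ into multiplication by $c^2$. This proves the claim.

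Since $M$ is torsion, $M\otimes^{\mathrm L}B\cong M\otimes^{\mathrm L}\mathrm R\Gamma B$. So multiplication by $c^2$ on $\operatorname{Tor}_i(M,B)$ factors through $\operatorname{Tor}_{i+d}(M,H)$. Now apply (3.2). ∎

### Proof of Theorem C

Take $\ell$ from (BS) and put $N=(n+4)\ell$, so that $c^N=(ac)^\ell$. This number does not depend on $T$.

Let $E_T$ be the injective hull of the residue field of $T$. For $u\in E_T$ put $J=\operatorname{Ann}_{R_{\mathfrak q}}u$. Since $E_T$ is torsion, we have $JS=\operatorname{Ann}_Su\supseteq P$ and $B\otimes_TE_T=B\otimes_{R_{\mathfrak q}}E_T$. Apply Proposition 3.1 to the cokernel of the inclusion $R_{\mathfrak q}/J\to E_T$, $1\mapsto u$. For $B$ as in that proposition and $b\in B$, we get
$$b\otimes u=0\text{ in }B\otimes_TE_T\quad\Longrightarrow\quad ab\in JB.\tag{3.3}$$

We also claim that
$$a\in\overline{JT}\quad\Longrightarrow\quad c^Nu=0.\tag{3.4}$$
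Indeed, by (3.1) we have $c\in P+P'\subseteq JS+P'$ for every minimal prime $P'\ne P$. So $ac$ is integral over $J$ modulo every minimal prime of $S$. Therefore $ac\in\overline{JS}\cap R_{\mathfrak q}=\overline J$, and $(ac)^\ell\in\overline{J^\ell}\subseteq J$.

(1) Let $\mathfrak t=\operatorname{tr}_T(B)$. The nonzero module $H^d_{\mathfrak q}(B)$ has Matlis dual $\operatorname{Hom}_T(B,\omega_T)$, and the canonical module $\omega_T$ embeds in $T$. Hence $\mathfrak t\neq0$.

Let $u\in E_T$ be killed by $\mathfrak t$. Every $T$-linear map $B\otimes_TE_T\to E_T$ has the form $b\otimes v\mapsto\phi(b)v$ with $\phi\in\operatorname{Hom}_T(B,T)$. Therefore $b\otimes u=0$ for all $b$. By (3.3), $aB\subseteq JB$, and so $a\mathfrak t\subseteq J\mathfrak t$. The determinant trick gives $a\in\overline{JT}$, and (3.4) gives $c^Nu=0$. Thus $c^N$ kills $(0:_{E_T}\mathfrak t)$, which means that $c^N\in\mathfrak t$.

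(2) Let $u\in0^*_{E_T}$, and choose $0\ne x\in T$ with $xu^q=0$ for $q\gg0$. By (3.3) for $B=F^e_*T$,
$$xa^q\in J^{[q]}T\subseteq(JT)^q\qquad\text{for all }q\gg0.$$
The valuative criterion gives $a\in\overline{JT}$, so $c^Nu=0$.

Finally, let $M$ be any $T$-module and $v\in0^*_M$. If $c^Nv\neq0$, then some map $M\to E_T$ does not kill $c^Nv$. This is impossible, because that map sends $v$ into $0^*_{E_T}$. ∎

### Proof of Corollary D

We return to a reduced ring $R$. Replace $c$ by a power lying in the conductor, take $N$ from Theorem C, and put $N'=N+1$. Let $S=\widehat{R_{\mathfrak q}}$.

(1) The image of evaluation at $1$, $\operatorname{Hom}_R(A,R)\to R$, commutes with flat base change. So it suffices to treat $S\subseteq A\otimes_RS$ for each $\mathfrak q$.

For a minimal prime $P$ of $S$, choose a prime $Q$ of $A\otimes_RS$ over $P$. The complete local domain $(A\otimes_RS)/Q$ has a big Cohen–Macaulay algebra $B$ [HH95, An], and $B$ is also big Cohen–Macaulay over $T=S/P$. Since $B$ is an algebra, every element of $\operatorname{tr}_T(B)$ has the form $\phi(1)$. We thus obtain $\phi_P:A\otimes_RS\to S/P$ with $\phi_P(1)=c^N$. By (3.1), $\sum_Pc_P\phi_P$ is a well-defined map to $S$, and it sends $1$ to $c^{N+1}$.

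(2) Let $M$ be an $S$-module and $u\in0^*_M$. For each $P$, the image of $u$ in $M/PM$ lies in the tight closure of zero over $S/P$. Hence $c^Nu\in PM$, and so $c_Pc^Nu=0$. Summing over $P$ gives $c^{N+1}u=0$.

For an $R$-module $M$, apply this to $M\otimes_RS$ for every $\mathfrak q$, noting that $R^\circ$ maps into $S^\circ$. ∎

## 4. A finiteness theorem for Frobenius

From now on rings have characteristic $p$ and arbitrary Krull dimension.

### Contents

Let $N$ be an $R$-module and $z=(z_1,\dots,z_r)\in N^r$. For an injective module $I$, put
$$Z_N(I)=\Big\{u\in I^r:\ \sum_i z_i\otimes u_i=0\text{ in }N\otimes_RI\Big\}\subseteq I^r=\operatorname{Hom}(R^r,I).$$
We call a submodule $U\subseteq R^r$ a *content* of $z$ if $Z_N(I)=\operatorname{Hom}(R^r/U,I)$ for every injective $I$.

Let $L$ run over the finitely generated submodules of $N$ that contain the $z_i$. Put
$$U_L=\{(\phi(z_1),\dots,\phi(z_r)):\phi\in\operatorname{Hom}(L,R)\}.$$
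These modules decrease as $L$ grows. Since $L\otimes I\cong\operatorname{Hom}(\operatorname{Hom}(L,R),I)$, we have
$$Z_L(I)=\operatorname{Hom}(R^r/U_L,I),\qquad Z_N(I)=\bigcup_LZ_L(I).\tag{4.1}$$

**Lemma 4.1.**

1. *The tuple $z$ has a content if and only if $U_L$ is constant for large $L$. The content is then this constant value.*
2. *Let $N\to N'$ remain injective after tensoring with any injective module. Then $z$ has content $U$ if and only if its image in $(N')^r$ does.*
3. *Let $R\to S$ be regular and $z\in(F^e_*R)^r$. If $z$ has content $U$, then its image in $(F^e_*S)^r$ has content $US$. If $R\to S$ is also faithfully flat and the image has a content, then so does $z$.*

*Proof.* (1) Sufficiency follows from (4.1). Conversely, let $U$ be a content. An embedding of $R^r/U$ in an injective module $I$ lies in $Z_N(I)$, hence in $Z_L(I)$ for large $L$. So $U_L\subseteq U$ for large $L$. An embedding of $R^r/U_L$ in an injective module $I$ lies in $Z_L(I)\subseteq Z_N(I)$. So $U\subseteq U_L$ for all $L$.

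(2) In this case $Z_N=Z_{N'}$.

(3) Put $N=F^e_*R$. By flatness, the modules $L\otimes S$ are cofinal among the finitely generated submodules of $N\otimes S$, and $U_{L\otimes S}=U_LS$. By (1), both assertions hold with $N\otimes_RS$ in place of $F^e_*S$. The Radu–André theorem says that the relative Frobenius $F^e_*R\otimes_RS\to F^e_*S$ of a regular map is faithfully flat [Ra, And]. It is therefore pure, and (2) applies. ∎

The goal of this section is the following theorem.

**Theorem 4.2.** *If $R$ is quasi-excellent, then every $z\in(F^e_*R)^r$ has a content.*

Fix $e$, put $q=p^e$, and write $F$ for $F^e$ in the rest of this section.

### The complete case

The following is a version of Fedder's computation.

**Lemma 4.3.** *Theorem 4.2 holds for a complete local ring $S$.*

*Proof.* Write $S$ as a quotient of $A=k[[x_1,\dots,x_n]]$. Put $A'=F_*A$ and $S'=A'\otimes_AS$. Choose generators $g_1,\dots,g_m$ of the $A'$-module $\operatorname{Hom}_{A'}(F_*S,S')$. They define a map $g:F_*S\to(S')^m$.

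We claim that $g\otimes_SI$ is injective for every injective $S$-module $I$. Write $I=\operatorname{Hom}_A(S,J)$ with $J$ injective over $A$. The module $J$ is a direct sum of modules $H^{\operatorname{ht}\mathfrak p}_{\mathfrak p}(A_{\mathfrak p})$, so $J'=A'\otimes_AJ$ is injective over $A'$. Since $A'$ is flat over $A$, for every finitely generated $A'$-module $M$ we have natural isomorphisms
$$M\otimes_AI\cong M\otimes_{A'}\operatorname{Hom}_{A'}(S',J')\cong\operatorname{Hom}_{A'}(\operatorname{Hom}_{A'}(M,S'),J').$$
The map $\operatorname{Hom}_{A'}(g,S')$ is surjective by construction. This proves the claim.

Next, a $k$-basis of $k^{1/q}$ and the monomials in the $x_i^{1/q}$ with exponents less than $q$ identify $A'$ with the $\mathfrak m_A$-adic completion of a free module $A^{(\Lambda)}$. The resulting map $A'\to A^\Lambda$ is pure. Indeed, for a finitely generated $A$-module $M$, the module $A'\otimes M$ is $\mathfrak m_A$-adically separated. Modulo $\mathfrak m_A^j$, the map $A'\otimes M\to A^\Lambda\otimes M=M^\Lambda$ is the inclusion of a direct sum in a direct product.

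So $S'\to S^\Lambda$ is pure. By Lemma 4.1(2), it suffices to treat a tuple $z$ in a product of copies of $S$.

Such a tuple is a family of vectors $a_\lambda\in S^r$. Let $U$ be their span, with generators $v_1,\dots,v_t$. If $\sum z_i\otimes u_i=0$, then projection to the factors gives $a_\lambda\cdot u=0$ for all $\lambda$. Conversely, write $a_\lambda=\sum_jw_{j\lambda}v_j$. Then
$$\sum_i z_i\otimes u_i=\sum_j(w_{j\lambda})_\lambda\otimes(v_j\cdot u),$$
which vanishes if $U\cdot u=0$. So $U$ is a content. ∎

### Spreading out

Let $R$ be quasi-excellent and fix a prime $\mathfrak p$. For $\mathfrak q\supseteq\mathfrak p$, write $s=s(\mathfrak q)=\dim R_{\mathfrak q}/\mathfrak pR_{\mathfrak q}$. Call a module $C$ *good* if, for general $\mathfrak q\supseteq\mathfrak p$, we have $H^i_{\mathfrak q}(C_{\mathfrak q})=0$ for all $i\ne s$.

**Lemma 4.4.** *Let $W$ be a finitely generated module supported in $V(\mathfrak p)$, and let $V\subseteq F_*W$ be a finitely generated $R$-submodule. Then $W$ and $F_*W/V$ are good.*

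*Proof.* Extensions of good modules are good, and we may invert elements outside $\mathfrak p$. So assume that $D=R/\mathfrak p$ is regular and that $W$ has a finite filtration with quotients $D$. Flat $D$-modules are good, so $W$ is good.

The module $F_*W/V$ has a finite filtration with quotients $D^{1/q}/V'$, where $V'$ is a finitely generated $D$-submodule. The domain $D'=D[V']\subseteq D^{1/q}$ is finite over $D$. Its regular locus is open. So after inverting a nonzero element of $D$, we may assume that $D'$ is regular and that $D'$ and $D'/V'$ are free over $D$.

Now $D'\to D^{1/q}$ is a map of regular rings that induces a homeomorphism on spectra. It is faithfully flat by [Ma, Theorem 23.1], so its cokernel is flat over $D'$, and hence over $D$. Thus $D^{1/q}/V'$ is flat over $D$, and is good. ∎

**Proposition 4.5.** *Assume that $R$ has a pointwise dualizing complex $\omega$. Let $N=F_*R$, let $z\in N^r$, and let $L\subseteq N$ be a finitely generated submodule containing the $z_i$. If $Z_L(E_{\mathfrak p})=Z_N(E_{\mathfrak p})$, then $Z_L(E_{\mathfrak q})=Z_N(E_{\mathfrak q})$ for general $\mathfrak q\supseteq\mathfrak p$.*

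*Proof.* Shift $\omega$ so that $\mathrm R\Gamma_{\mathfrak p}\omega_{\mathfrak p}\cong E_{\mathfrak p}$. Then $\mathrm R\Gamma_{\mathfrak q}\omega_{\mathfrak q}\cong E_{\mathfrak q}[-s]$ for all $\mathfrak q\supseteq\mathfrak p$. For a complex $C$, put
$$h_{\mathfrak q}(C)=H^s_{\mathfrak q}(C_{\mathfrak q}).$$
This functor commutes with $F_*$, and $h_{\mathfrak q}(M\otimes^{\mathrm L}\omega)=M\otimes E_{\mathfrak q}$ for every module $M$.

Tensoring $R^r\xrightarrow{z}L\to N$ with $\omega$ gives
$$X\xrightarrow{\ \alpha\ }X'\xrightarrow{\ \beta\ }F_*Y,\qquad X=\omega^r,\quad X'=L\otimes^{\mathrm L}\omega,\quad Y=\mathrm LF^*\omega.$$
Here $X,X',Y\in D^-_f(R)$. The equality $Z_L(E_{\mathfrak q})=Z_N(E_{\mathfrak q})$ is equivalent to
$$\operatorname{im}h_{\mathfrak q}(\alpha)\cap\ker h_{\mathfrak q}(\beta)=0.\tag{4.2}$$

*A consequence of local duality.* For $C\in D^-_f(R)$, the module $C^\dagger=\operatorname{Hom}_{D(R)}(C,\omega)$ is finitely generated, and $h_{\mathfrak q}(C)\cong\operatorname{Hom}(C^\dagger,E_{\mathfrak q})$ naturally in $C$.

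Consider a submodule of $h_{\mathfrak q}(C)$ that is a finite intersection of kernels and images of maps induced by fixed morphisms of $D^-_f(R)$. It has the form $\operatorname{Hom}(C^\dagger/G,E_{\mathfrak q})$ with $G$ independent of $\mathfrak q$. An inclusion between two such submodules amounts to an inclusion $G'_{\mathfrak q}\subseteq G_{\mathfrak q}$. Therefore:

**(D)** If such an inclusion holds at $\mathfrak p$, it holds for general $\mathfrak q\supseteq\mathfrak p$.

*Koszul approximations.* Let $x_1,\dots,x_m$ generate $\mathfrak p$. Let $K_n$ be the Koszul cochain complex on $x_1^n,\dots,x_m^n$, with the usual compatible maps $K_n\to K_{n+1}\to R$. Write $C_n=K_n\otimes C$. Then
$$h_{\mathfrak p}(C_n)=H^0(C_n)_{\mathfrak p},\qquad h_{\mathfrak p}(C)=\varinjlim_nh_{\mathfrak p}(C_n),\qquad (F_*Y)_n=F_*(Y_{qn}).$$

Fix $n$, and let $C$ be one of $X$, $X'$, $F_*Y$. The cohomology modules of $C_n$ are supported in $V(\mathfrak p)$ and vanish in high degrees. They are good by Lemma 4.4. Hence the local cohomology at $\mathfrak q$ of $\tau^{<0}C_n$ lies in degrees $<s$. For general $\mathfrak q$, that of $\tau^{>0}C_n$ lies in degrees $>s$. So the maps $C_n\to\tau^{\ge0}C_n\leftarrow H^0(C_n)$ give a natural isomorphism
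$$h_{\mathfrak q}(C_n)\cong h_{\mathfrak q}(H^0(C_n))\qquad\text{for general }\mathfrak q\supseteq\mathfrak p.\tag{4.3}$$
We will use this for only finitely many $n$.

*Step 1. There is an $n$ such that, for general $\mathfrak q$, every element of $\operatorname{im}h_{\mathfrak q}(\alpha)$ killed by $\mathfrak p$ comes from $h_{\mathfrak q}(X_n)$.*

At $\mathfrak p$, these elements form a module of finite length, because $h_{\mathfrak p}(X')=L\otimes E_{\mathfrak p}$ is artinian over $R_{\mathfrak p}$. So a large $n$ works at $\mathfrak p$. Being killed by $\mathfrak p$ means lying in the kernel of each $x_i$, so (D) applies.

*Step 2. There is an $n'\ge n$ such that, for general $\mathfrak q$, every element of $h_{\mathfrak q}((F_*Y)_n)$ that vanishes in $h_{\mathfrak q}(F_*Y)$ already vanishes in $h_{\mathfrak q}((F_*Y)_{n'})$.*

This is a statement about the maps $Y_{qn}\to Y_{qn'}\to Y$ of $D^-_f(R)$. It holds at $\mathfrak p$ for large $n'$, since $h_{\mathfrak p}(Y_{qn})$ has finite length. Again (D) applies.

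*Step 3. Let $V$ be the kernel of $H^0(X_n)\to H^0((F_*Y)_{n'})$. For general $\mathfrak q$, the sequence*
$$h_{\mathfrak q}(V)\to h_{\mathfrak q}(X_n)\to h_{\mathfrak q}((F_*Y)_{n'})$$
*is exact.*

The cokernel of $H^0(X_n)\to F_*H^0(Y_{qn'})$ is good by Lemma 4.4. So for general $\mathfrak q$, the functor $h_{\mathfrak q}$ preserves the injection $H^0(X_n)/V\to H^0((F_*Y)_{n'})$. The assertion now follows from the long exact sequence for $V\subseteq H^0(X_n)$ and from (4.3).

*Step 4. For general $\mathfrak q$, the composite $h_{\mathfrak q}(V)\to h_{\mathfrak q}(X_n)\to h_{\mathfrak q}(X')$ is zero.*

The module $V_{\mathfrak p}$ maps to zero in $h_{\mathfrak p}(F_*Y)$. By the hypothesis (4.2) at $\mathfrak p$, it maps to zero in $h_{\mathfrak p}(X')$. Since $V$ is finitely generated, there is an $n''\ge n$ such that $V\to H^0(X'_{n''})$ vanishes at $\mathfrak p$, and hence on a neighbourhood of $\mathfrak p$. By (4.3), $h_{\mathfrak q}(V)$ maps to zero in $h_{\mathfrak q}(X'_{n''})$ for general $\mathfrak q$, and so also in $h_{\mathfrak q}(X')$.

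*Conclusion.* Let $\mathfrak q$ satisfy Steps 1–4, and suppose that (4.2) fails. The module $h_{\mathfrak q}(X')$ is $\mathfrak q$-power torsion, so the intersection in (4.2) contains an element $\xi\neq0$ killed by $\mathfrak p$. By Step 1, $\xi$ comes from some $\eta\in h_{\mathfrak q}(X_n)$. By Step 2, $\eta$ vanishes in $h_{\mathfrak q}((F_*Y)_{n'})$. By Step 3, $\eta$ comes from $h_{\mathfrak q}(V)$. By Step 4, $\xi=0$, a contradiction. ∎

### Proof of Theorem 4.2

By Lemmas 2.1 and 4.1(3), we may assume that $R$ has a pointwise dualizing complex. Put $N=F_*R$.

Let $\mathfrak p$ be a prime. By Lemmas 4.3 and 4.1(3), $z$ has a content over $R_{\mathfrak p}$. By Lemma 4.1(1), some $L$ satisfies $Z_L(E_{\mathfrak p})=Z_N(E_{\mathfrak p})$. By Proposition 4.5, the same $L$ works for general $\mathfrak q\supseteq\mathfrak p$.

By (N), a sum $L$ of finitely many such modules satisfies $Z_L(E_{\mathfrak q})=Z_N(E_{\mathfrak q})$ for every prime $\mathfrak q$. Every injective module is a direct sum of modules $E_{\mathfrak q}$. So $Z_L=Z_N$, and $U_L$ is a content. ∎

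## 5. Proofs of Theorems A and B

### Proof of Theorem A

For $x\in R$, let $t_e(x)\subseteq R$ be the content of $F^e_*x$, which exists by Theorem 4.2. For every module $M$ and every $u\in M$,
$$xu^{p^e}=0\quad\Longrightarrow\quad t_e(x)u=0,\qquad\text{with equivalence if $M$ is injective.}\tag{5.1}$$
For injective $M$ this is the definition. The general case follows by embedding $M$ in an injective module.

Suppose that $R_{\mathfrak q}$ is regular, and let $u$ generate the socle of $E_{\mathfrak q}$. By flatness of Frobenius, $u^{p^e}$ has annihilator $\mathfrak q^{[p^e]}R_{\mathfrak q}$ in $R_{\mathfrak q}$. So (5.1) gives
$$x\notin\mathfrak q^{[p^e]}R_{\mathfrak q}\quad\Longrightarrow\quad t_e(x)\not\subseteq\mathfrak q.\tag{5.2}$$

*Part (1) when $R_c$ is regular.* By (5.2), every prime containing $t_1(1)$ contains $c$. After replacing $c$ by a power, we have $c\in t_1(1)$. Thus, in every module, $v^p=0$ implies $cv=0$.

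It follows by induction that, for every power $q$ of $p$,
$$v^q=0\quad\Longrightarrow\quad c^2v=0.\tag{5.3}$$
Indeed, if $v^{pq}=0$, then $c^2v^p=0$ by induction. Hence $(cv)^p=0$, and so $c^2v=0$.

Let $u\in0^*_M$. Choose $x\in R^\circ$ and $e_0$ with $xu^{p^e}=0$ for all $e\ge e_0$. For each $q$, apply (5.1) to the element $u^q$. This shows that $\mathfrak b=\sum_{e\ge e_0}t_e(x)$ kills $u^q$ for every $q$.

By (5.2) and Krull's intersection theorem, every prime containing $\mathfrak b$ contains $c$. So $c^m\in\mathfrak b$ for some $m$. For $q\ge m$ we get $(cu)^q=0$, and (5.3) gives $c^3u=0$. Hence $c^3\in\tau_b(R)$.

*Part (2).* The regular locus of $R$ is open and contains the minimal primes. So there is a $c\in R^\circ$ with $R_c$ regular. Since $R\to S$ is regular, $c\in S^\circ$ and $S_c$ is regular. By the case just proved, we may replace $c$ by a power that is a big test element of both $R$ and $S$.

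If $u\in0^*_M$, then $u^q\in0^*_{F^{e*}M}$ for all $e$. Therefore $u\in0^*_M$ if and only if $cu^q=0$ for all $q$. Put $\mathfrak a=\sum_{e\ge0}t_e(c)$. By (5.1), $\mathfrak a$ kills every $0^*_M$, and $0^*_I=(0:_I\mathfrak a)$ for every injective $I$. Taking $I$ to contain $R/\mathfrak a$, we obtain
$$\tau_b(R)=\sum_{e\ge0}t_e(c).$$
The same formula holds over $S$. By Lemma 4.1(3), each $t_e(c)$ commutes with base change to $S$. Hence $\tau_b(S)=\tau_b(R)S$.

*Part (1) in general.* If $R_c$ is strongly $F$-regular, then (2) gives $\tau_b(R)_c=\tau_b(R_c)=R_c$. So a power of $c$ lies in $\tau_b(R)$.

*Part (3).* A big test element was constructed in the proof of (2). Complete stability follows from (2) applied to $R\to\widehat{R_{\mathfrak q}}$. ∎

### Proof of Theorem B

The module $N=F_*R$ is flat. Taking preimages in a free module, we may assume that the $M_\lambda$ are submodules of $R^r$. Let $z\in N^r=R^r\otimes N$, and let $U$ be its content.

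Given a submodule $M\subseteq R^r$, choose a map $u:R^r\to I$ with kernel $M$ and with $I$ injective. By flatness, $M\otimes N$ is the kernel of $u\otimes N$. Therefore
$$z\in M\otimes N\iff u\in Z_N(I)\iff U\subseteq M .$$
If $z$ lies in every $M_\lambda\otimes N$, then $U\subseteq\bigcap M_\lambda$, and so $z\in(\bigcap M_\lambda)\otimes N$. The opposite inclusion is clear. ∎
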